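\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\bx}{\mathbf{x}}\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}\newcommand{\bu}{\mathbf{u}}
\newcommand{\F}{\mathbb{F}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}\newcommand{\cB}{\mathcal{B}}
\newcommand{\wt}{\mathsf{wt}}\newcommand{\vt}{\mathsf{VT}}
\newcommand{\sig}{\mathsf{sig}}

\title{Correcting a Single Edit: Binary Codes Larger Than Levenshtein's by a Constant Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A(n)$ be the largest size of a binary code of length $n$ that corrects one insertion, deletion or substitution. Levenshtein proved in 1965 that $2^n/(2n)\le A(n)\le 2^n/(n+1)$. The upper bound is asymptotically attained if only deletions occur, and also if only substitutions occur. For the combined channel, it has remained open whether Levenshtein's code is asymptotically optimal.

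We show that it is not: there is an absolute constant $c>0$ such that $A(n)\ge(1+c)2^n/(2n)$ for all sufficiently large $n$. The main ingredient is a position-estimation sketch that handles deletions and substitutions together and takes nearly the minimum possible number of values. It is built recursively, by cutting a sequence at minima of its $\pm1$ walk and sending the syndromes of rare exceptional blocks into a Kakeya-type set. We apply this sketch to a short head of the codeword, and a weighted VT constraint to a locally balanced tail. The constant $c$ obtained in this way is extremely small.
\end{abstract}

\section{Introduction}
An \emph{edit} is the insertion, deletion or substitution of one symbol. Codes correcting edits go back to Levenshtein \cite{Lev}, who took the checksum of Varshamov and Tenengolts \cite{VT} modulo $2n$. He showed that each of the sets
\begin{equation}\label{eq_lev}
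\Big\{\bx\in\{0,1\}^n:\ \textstyle\sum_{i=1}^n ix_i\equiv a\pmod{2n}\Big\}
\end{equation}
corrects a single edit. Together with the Hamming bound, this shows that the largest size $A(n)$ of a binary single-edit correcting code satisfies
\begin{equation}\label{eq_gap}
\frac{2^n}{2n}\le A(n)\le\frac{2^n}{n+1}.
\end{equation}
Later research has gone in three directions.

The first concerns a single error of one type, where the leading constant is known. The largest binary single-deletion correcting code has size $(1+o(1))2^n/n$ \cite{Lev}, and Chee, Vu and Vu \cite{CVV} recently showed that VT codes are optimal up to an exponentially small relative error. For one substitution, Hamming codes are perfect, and Kabatyanskii and Panchenko \cite{KP} obtained size $(1+o(1))2^n/n$ at every length.

The second concerns a single edit over larger alphabets. Cai \textit{et al.} \cite{Cai} and Gabrys \textit{et al.} \cite{GGRW} constructed quaternary codes with redundancy $\log n+O(\log\log n)$. Ye, Sun and Ge \cite{YSG26} reached $\log n+O(1)$ over every fixed alphabet.

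The third concerns a fixed number $t\ge2$ of edits. Here efficient codes with leading redundancy $2t\log n$ are known \cite{GSY,LSYG}, and En Gad \cite{EnGad} lowered the existence bound to $(2t-1)\log n+O(\log\log n)$.

None of these works narrows the factor of two in \eqref{eq_gap}. The surveys of prior work in \cite{YSG26,LSYG} still give \eqref{eq_lev} for the binary alphabet, and we know of no asymptotic improvement of either side of \eqref{eq_gap}. This paper contributes the following:
\begin{itemize}
\item binary single-edit correcting codes of size at least $(1+c)2^n/(2n)$, for an absolute constant $c>0$ and all large $n$ (Theorem~\ref{thm_main}), so that Levenshtein's codes are not asymptotically optimal;
\item a sketch with at most $m/(0.95K)$ values that separates, for almost all sequences of length $m$, all confusable pairs missed by a fixed checksum of constant period $K$ (Theorem~\ref{thm_sketch}).
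\end{itemize}
We make no attempt to optimize $c$, and we do not give an efficient encoder.

\subsection{Comparison}
\subsubsection{the factor of two}
A substitution at position $i$ changes the checksum in \eqref{eq_lev} by $+i$ or by $-i$. Every position therefore occupies two syndromes. A Hamming code needs only one, since signs disappear in characteristic two, but its syndrome is scrambled by a deletion. Deletions use only half of the $2n$ syndromes in \eqref{eq_lev}, and we exploit this spare room. On a small fraction of the positions we use a checksum that spends about one syndrome per position on substitutions and a large constant number per position on deletions. The difficulty is to keep that constant independent of $n$.

\subsubsection{position estimation}
On a locally balanced sequence, the change of a VT checksum reveals the approximate position of a deletion. This principle appears in \cite{GYM,Cai,YSG25}, and we use it on the tail of the codeword, with non-uniform weights as in \cite{GGRW}. Checksums of this kind are integer-valued, so they have the sign problem just described. The sketch that we use on the head takes values in characteristic two.

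\subsubsection{other tools}
Several ingredients are adapted from elsewhere. Cutting a sequence at local minima of a score is the idea behind winnowing \cite{SWA}. Tolerating one faulty block at each scale is a standard device in multiscale error correction \cite{Gacs}. Choosing a small modulus that depends on the input comes from Linial's colour reduction \cite{Linial} and from syndrome compression \cite{SGB}. Small sets containing a translate of every low-dimensional subspace are studied in \cite{ABS,KLSS}. We prove the versions that we need.

Section~\ref{sec_pre} fixes notation, and Section~\ref{sec_aux} collects three auxiliary tools. The position-estimation sketch is built in Section~\ref{sec_sketch} and the codes in Section~\ref{sec_code}. Section~\ref{sec_con} concludes.

\section{Preliminary}\label{sec_pre}
Let $\Sigma=\{0,1\}$, $[a,b]=\{a,\ldots,b\}$ and $[b]=[1,b]$. For a sequence $\bx$, we write $|\bx|$ for its length, $\bx_J$ for its restriction to an interval $J$, $\wt(\bx)=\sum_ix_i$ and $\vt(\bx)=\sum_iix_i$. Logarithms are to base $2$.

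\begin{definition}
Two distinct sequences $\bx,\by\in\Sigma^n$ are \emph{confusable} if
\begin{enumerate}
\item[(S)] they differ in exactly two positions, or
\item[(D)] they have a common subsequence of length $n-1$.
\end{enumerate}
\end{definition}
Hamming distance one is an instance of (D), and (D) is equivalent to having a common supersequence of length $n+1$ \cite{Lev}. Hence a code corrects a single edit if and only if it contains no confusable pair. Every confusable pair has an \emph{intermediate} sequence $\bz$, obtained from each of them by one substitution in case (S) and by one deletion in case (D).

For a confusable pair, $p\le p'$ always denote the first and last positions at which $\bx$ and $\by$ differ. In case (D), after exchanging $\bx$ and $\by$ if necessary,
\begin{equation}\label{eq_shift}
y_i=x_{i+1}\qquad\text{for }p\le i<p'.
\end{equation}
It follows that, for every interval $J$, the restrictions $\bx_J$ and $\by_J$ of a confusable pair are equal or confusable.

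\begin{lemma}\label{lem_vt}
Suppose that \eqref{eq_shift} holds, and let $0<w_p<\cdots<w_{p'}$. Put $\Delta=\sum_{i=p}^{p'}w_i(x_i-y_i)$ and
\[
S_b=\sum_{p<i\le p',\ x_i=b}(w_i-w_{i-1}),\qquad b\in\Sigma .
\]
If $x_p=y_{p'}$, then $|\Delta|=S_{1-x_p}>0$. Otherwise $|\Delta|=w_p+S_{x_p}$. In both cases $0<|\Delta|\le w_{p'}$.
\end{lemma}
\begin{IEEEproof}
By \eqref{eq_shift}, $\Delta=w_px_p+S_1-w_{p'}y_{p'}$, and $S_0+S_1=w_{p'}-w_p$. This gives both formulas. If $x_p=y_{p'}$, then $p<p'$ and $x_{p'}=1-x_p$, so $S_{1-x_p}>0$.
\end{IEEEproof}

In particular, every confusable pair of length $n$ satisfies $0<|\vt(\bx)-\vt(\by)|\le2n$.

The ratio $A(n)/2^n$ is non-increasing in $n$. Indeed, we may keep the codewords with the more frequent last symbol and remove that symbol.

\begin{remark}
Every code in \eqref{eq_lev} has size $(1+o(1))2^n/(2n)$. For $1\le j<2n$ we have $\sum_{i=1}^n\sin^2(\pi ij/2n)\ge n/2$. Hence every nontrivial Fourier coefficient of the distribution of $\vt(\bx)\bmod 2n$ has absolute value $\prod_i|\cos(\pi ij/2n)|\le e^{-n/4}$.
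\end{remark}

\section{Auxiliary Results}\label{sec_aux}
\subsection{a periodic checksum}
Let $s$ be a large power of two, and put $k=s^2$ and $K=s(k-1)$. Let $v_0,\ldots,v_{k-2}$ be the nonzero elements of $\F_k$. Given an offset $o\in\Z_K$, write $i+o\equiv u+sj\pmod K$ with $0\le u<s$ and $0\le j<k-1$. We say that position $i$ lies in \emph{group} $u$ and has \emph{column} $v_j$. Define $\eta^o(\bx)\in\F_k^s$ by letting its $u$-th coordinate be the sum of the columns of the ones of $\bx$ in group $u$. A substitution changes exactly one coordinate of $\eta^o$.

\begin{definition}
Two confusable sequences \emph{conflict} if $\wt(\bx)\equiv\wt(\by)\pmod 2$ and $\eta^o(\bx)=\eta^o(\by)$ for some $o$. The conflict has type (S) or (D) according to the condition that they satisfy.
\end{definition}
If $\bx$ and $\by$ conflict and differ only inside an interval $J$, then $\bx_J$ and $\by_J$ conflict.

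\begin{lemma}\label{lem_eta}
\begin{enumerate}[(i)]
\item In a conflict of type (S), $K$ divides $p'-p$. Hence $p'-p\ge K$ and $|\vt(\bx)-\vt(\by)|\ge K$.
\item A uniformly random $\bx\in\Sigma^m$ has a conflict of type (D) with probability at most $2Km^22^{-s}$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
For (i), the two positions must have the same group and the same column.

For (ii), fix $p$, $p'$, the offset and the direction of the shift. These choices determine $\by$ from $\bx$. Any $s$ consecutive positions lie in distinct groups, so a conflict requires $p'-p\ge s$. At $p'-p$ consecutive positions, the bits of $\bx+\by$ are sums of adjacent bits of $\bx$, and so they are independent and uniform. Condition on all but $s$ consecutive ones. Each remaining bit affects its own coordinate of $\eta^o(\bx)+\eta^o(\by)$, so all coordinates vanish with probability at most $2^{-s}$.
\end{IEEEproof}

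\subsection{stable cuts}
Number the gaps of $\bx$ by $0,\ldots,|\bx|$, where gap $i$ follows $x_i$. The \emph{height} of gap $i$ is $H_{\bx}(i)=\sum_{j\le i}(2x_j-1)$. For a large power of two $Q$, put
\[
\lambda=Q^{17},\qquad\sigma=Q^{18},\qquad\ell=Q^{35},\qquad\kappa=(\log Q)^2 .
\]
A \emph{$Q$-window} is an interval $W=[t,t+\ell]$ of gaps. We write $W(u)=[t-u,t+\ell+u]$. The \emph{cut} $c(\bx)$ in $W$ is the leftmost gap of $W$ of minimum height.

\begin{definition}
The window $W$ is \emph{stable} in $\bx$ if the set
\[
Z=\{i\in W(\sigma):H_{\bx}(i)\le\min\nolimits_{W(\sigma)}H_{\bx}+6\}
\]
lies in $W(-\sigma)$, has diameter at most $\lambda$, and has at most $\kappa$ elements.
\end{definition}
If $W$ is stable, then $c=c(\bx)$ lies in $Z$ and $x_cx_{c+1}=01$. The \emph{offset set} $Z-c$ depends only on the $\lambda$ symbols on each side of the cut. Moreover, suppose that a prefix not meeting $W(\sigma)$ is replaced by a sequence whose length differs by at most $\sigma$. Then the new cut lies between the same two symbols as the old one.

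Let $\by$ arise from $\bx$ by $r$ edits. There is a natural non-decreasing map $\gamma$ from the gaps of $\by$ to those of $\bx$. For one edit, $\gamma(i)=i$ before the edit, and after it $\gamma(i)$ is $i+1$, $i-1$ or $i$ for a deletion, insertion or substitution, respectively. The map $\gamma$ moves gaps by at most $r$, misses at most $r$ gaps, and satisfies $|\gamma^{-1}(X)|\le|X|+r$. It distorts height differences by at most $2r$. Therefore, if $c$ is a gap of $\bx$ and $J\supseteq[c-2r,c+2r]$ is an interval of gaps of $\by$, then
\begin{equation}\label{eq_height}
H_{\bx}(\gamma(i))-H_{\bx}(c)\le H_{\by}(i)-\min\nolimits_JH_{\by}+3r\qquad(i\in J).
\end{equation}
For a stable window and $r\le2$, this gives $\gamma(c(\by))\in Z$, and hence
\begin{equation}\label{eq_disp}
c(\by)-c(\bx)\in(Z-c(\bx))+[-2,2].
\end{equation}

Now take windows $W_0,\ldots,W_T$ in increasing order, possibly with different values of $Q$, whose enlargements $W_a(4\sigma)$ are disjoint. Their cuts divide $\bx$ into \emph{pieces} $\bx^{(0)},\ldots,\bx^{(T+1)}$. Write $\F_4=\{0,1,\xi,\xi+1\}$, and define the \emph{flag}
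\[
f(\bx)=\wt(\bx)+\xi|\bx|\in\F_4 .
\]
The flag is additive under concatenation, and every edit changes it.

\begin{lemma}\label{lem_pieces}
Suppose that all windows are stable in $\bx$ and in $\by$.
\begin{enumerate}[(i)]
\item If $\by$ arises from $\bx$ by one edit, then one of the following holds.
\begin{itemize}
\item The edit is \emph{clean}: one piece undergoes an edit, and the others are unchanged.
\item The edit is \emph{shifting}: exactly two consecutive pieces change, and both change length. The edit lies within $\lambda+1$ of their common cut. A suffix of the first piece and a prefix of the second, of length at most $2\lambda$, are replaced by sequences of length at most $2\lambda$.
\end{itemize}
In particular, a piece that changes also changes its length or its flag.
\item If $\bx$ and $\by$ satisfy (D) and have the same cuts, then they differ in exactly one piece.
\end{enumerate}
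\end{lemma}
\begin{IEEEproof}
(i) If the edit is farther than $\lambda+1$ from a cut, it changes all heights in the corresponding set $Z$ by the same amount. Since $\gamma(c(\by))\in Z$, that cut stays between the same two symbols. So at most one cut $c=c(\bx)$ is affected, and \eqref{eq_disp} bounds its displacement.

It remains to show that if both adjacent pieces change, then both change length. For a substitution, one unchanged length forces the cut to stay, and then only one piece changes. Otherwise, by symmetry, assume that $x_i$ is deleted.
\begin{itemize}
\item If the left piece changes but keeps its length, then $c(\by)=c$ and $i\le c$. This gives $0=y_c=x_{c+1}=1$.
\item If the right piece changes but keeps its length, then $c(\by)=c-1$ and $i>c$. This gives $1=y_c=x_c=0$.
\end{itemize}
Both are impossible.

(ii) A common cut $c$ with $p\le c<p'$ would give $0=y_c=x_{c+1}=1$ by \eqref{eq_shift}.
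\end{IEEEproof}

Call $W$ \emph{robust} in $\bx$ if the set
\[
Z^*=\{i\in W(4\sigma):H_{\bx}(i)\le\min\nolimits_{W(4\sigma)}H_{\bx}+30\}
\]
lies in $W(-4\sigma)$, has diameter at most $\lambda/2$, and has at most $\kappa/2$ elements.

\begin{lemma}\label{lem_robust}
\begin{enumerate}[(i)]
\item For uniformly random $\bx$, a $Q$-window is robust with probability $1-O(Q^{-8.5})$.
\item Let $W$ be robust in $\bx$. Let $\by$ arise from $\bx$ by at most $8$ edits and by replacements of prefixes and suffixes that avoid $W(4\sigma)$, where the prefix replacements change the length by at most $2\sigma$ in total. Then $W$ is stable in $\by$, and its cut corresponds to a gap of $Z^*$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
(i) For a simple random walk starting at $0$, let $a(n)$ be the probability of staying at or above $-30$ for $n$ steps. Let $b(n)$ be the probability of doing so and ending at or below $30$. The reflection principle \cite[Ch.~III]{Feller} gives $a(n)=O((n+1)^{-1/2})$ and $b(n)=O(n^{-3/2})$.

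Number the gaps of $W(4\sigma)$ by $0,\ldots,L$. By independence of increments, gaps $i_1<\cdots<i_r$ all lie in $Z^*$ with probability at most
\[
a(i_1)\,b(i_2-i_1)\cdots b(i_r-i_{r-1})\,a(L-i_r).
\]
The sum $\sum_ia(i)a(n-i)$ is bounded uniformly in $n$. We now apply the estimate three times.
\begin{itemize}
\item With $r=1$, the set $Z^*$ leaves $W(-4\sigma)$ with probability $O(\sqrt{\sigma/\ell})$.
\item With $r=2$, its diameter exceeds $\lambda/2$ with probability $O(\lambda^{-1/2})$.
\item For every $r$, we get $\mathbb{E}\binom{|Z^*|}{r}\le C^r$ for an absolute constant $C\ge1$. Taking $r=\lfloor\kappa/4C\rfloor$ gives $\Pr[|Z^*|>\kappa/2]\le(2Cr/\kappa)^r\le2^{-r}\le Q^{-9}$.
\end{itemize}

(ii) Gaps near $W$ move by at most $2\sigma+8\le3\sigma$, and the replacements do not change height differences there. By \eqref{eq_height} with $r=8$, the set $Z$ of $\by$ is mapped into $Z^*$. The three conditions for stability follow.
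\end{IEEEproof}

\subsection{a Kakeya-type set}
The next lemma provides a small \emph{pool} $\cP$ of syndromes that can be lent to any one block.

\begin{lemma}\label{lem_pool}
Let $F=E\oplus R$ be a finite vector space over $\F_4$, where $E=(\F_4^d)^{65}$ and $d\ge5$. Put $T=|F|(1-256\cdot4^{-d})$. There are a set $\cP$ with $R\subseteq\cP\subseteq F$, distinct vectors $\alpha_1,\ldots,\alpha_T$, and vectors $u_1,\ldots,u_T$ with the following properties. Let $U_e$ be the span of the $\alpha_a$ with $|a-e|\le1$.
\begin{enumerate}[(i)]
\item $\phi\alpha_a+\phi'\alpha_{a+1}\notin\cP$ for all $a<T$ and all $(\phi,\phi')\in\F_4^2\setminus\{(0,0)\}$.
\item $u_e+U_e+R\subseteq\cP\setminus R$ for all $e\in[T]$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
Let $\cP$ consist of the vectors in which one of the first $64$ blocks of the $E$-component is zero. This set is invariant under scalars and under translation by $R$, and $|\cP|\le64\cdot4^{-d}|F|$. Choose $\alpha_1\notin\cP$. Then choose each $\alpha_{a+1}$ outside $\cP+\F_4\alpha_a$ and different from the earlier vectors. This is possible since $T\le|F|-4|\cP|$, and it gives (i).

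List the at most $64$ elements of $U_e$. Let the $i$-th block of $u_e$ equal the $i$-th block of the $i$-th element. Choose the $65$-th block of $u_e$ to differ from that of every element of $U_e$. This gives (ii).
\end{IEEEproof}

\section{A Position-Estimation Sketch}\label{sec_sketch}
This section proves the following theorem. Pairs that do not conflict will be separated by $\eta^0$ and the parity of the weight.

\begin{theorem}\label{thm_sketch}
Fix a sufficiently large power of two $s$. For every sufficiently large integer $\nu$, there are
\begin{itemize}
\item an $\F_2$-space $V$ of size $4^\nu$, a subspace $M\ne0$, and a linear map $\iota$ on $V$ that vanishes on $M$, with $|M|,|\iota(V)|\le2^{O(\sqrt\nu)}$;
\item a length $m\ge0.95K\cdot4^\nu$, a set $\cG\subseteq\Sigma^m$ of size $(1-o(1))2^m$, and a map $h$ from binary sequences to $V$,
\end{itemize}
such that the following hold for every $\bx\in\cG$.
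\begin{enumerate}[(i)]
\item If $\by$ conflicts with $\bx$, then $h(\bx)\ne h(\by)$.
\item If $\bz$ arises from $\bx$ by one edit and $\iota(h(\bx)+h(\bz))=0$, then $h(\bx)+h(\bz)\in M$.
\item If $\bz$ is $\bx$ without its last symbol, then $h(\bx)+h(\bz)\in M$.
\end{enumerate}
\end{theorem}

The construction resembles a recursive Hamming code. A sequence is cut into children, the sketches of the children are added, and one new coordinate identifies the child whose flag has changed. Two things can go wrong. An edit may move a cut; we absorb this in short margins at the ends of each child. A child may also be exceptional; we then give it a VT checksum and send its syndromes into the pool of Lemma~\ref{lem_pool}.

\subsection{Parameters and Good Sequences}
Fix a large absolute constant $t_1$, and let $t_{j+1}\in\{t_j+1,t_j+2\}$ for $j\ge1$. Put $Q_j=4^{t_j}$ and $\Lambda_j=Q_j^{37}$. Let $\lambda_j,\sigma_j,\ell_j$ be the parameters of a $Q_j$-window. Put $Q_*=Q_1^{100}$. Then fix $s$, large in terms of $t_1$; in particular, $K\ge Q_*^{36}$. Define
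\begin{gather*}
T_1=Q_1^{500}-8Q_1^{448},\qquad T_j=Q_j\big(1-256\cdot4^{-\lfloor t_j/200\rfloor}\big)\quad(j\ge2),\\
m_0=\lfloor0.99K\rfloor,\qquad m_j=T_jm_{j-1}+2\Lambda_j\quad(j\ge1).
\end{gather*}
The sketch of level $j$ will take values in an $\F_2$-space $V_j$, where $|V_1|=Q_1^{500}$ and $|V_j|=Q_j|V_{j-1}|$. Since $Q_{j+1}\le16Q_j$ and $\sum_j4^{-\lfloor t_j/200\rfloor}$ is arbitrarily small for large $t_1$, we have for all $j\ge1$
\begin{equation}\label{eq_par}
2\lambda_{j+1}\le\sigma_j,\quad16\ell_{j+1}\le\Lambda_j,\quad|V_j|\ge Q_{j+1}^{448},\quad0.95K|V_j|\le m_j\le K|V_j| .
\end{equation}

At level $j$ we consider sequences whose length is within $\Lambda_j/4$ of $m_j$. For $0\le a\le T_j$, the window $W_a$ starts at gap $\Lambda_j+am_{j-1}$. All these are $Q_j$-windows, except that at level $1$ the windows with $0<a<T_1$ are $Q_*$-windows. The first and last pieces are the \emph{margins}, and they have length at most $2\Lambda_j$. The other pieces are the \emph{children}, and their concatenation is the \emph{core}.

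An \emph{end modification} replaces a prefix and a suffix, each of length at most $\Lambda_j/4$, by arbitrary sequences, changing each of the two lengths by at most $\sigma_j$. If all windows are stable, an end modification changes only the margins. By \eqref{eq_par}, a shifting edit at level $j+1$ acts on each affected child as an end modification of level $j$. Let $\cN_r(\bx)$ be the set of sequences obtained from $\bx$ by an end modification, possibly trivial, followed by at most $r$ edits.

Call level $j$ \emph{low} if $Q_j<K^4$. Level $1$ is low.

\begin{definition}
A sequence is \emph{admissible} at level $j$ if its length is within $\Lambda_j/4$ of $m_j$ and
\begin{itemize}
\item all its windows are stable;
\item when the level is low, its core has no conflict of type (D);
\item when $j\ge2$, at most one of its children is not good at level $j-1$.
\end{itemize}
A sequence $\bx$ is \emph{good} at level $j$ if every member of $\cN_2(\bx)$ is admissible and, when $j\ge2$, there is one index $e$ such that in every member of $\cN_2(\bx)$ all children other than the $e$-th are good. Let $\cG_j$ be the set of good sequences.
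\end{definition}

\begin{lemma}\label{lem_density}
Let $\bx$ be uniformly random, of a fixed length within $\Lambda_j/8$ of $m_j$. For every $r\ge0$,
\[
\Pr[\cN_r(\bx)\not\subseteq\cG_j]\le Q_j^{r-7}.
\]
\end{lemma}
\begin{IEEEproof}
We may assume $r\le6$, and we use induction on $j$. Consider the sequences $\bx''\in\cN_2(\bx')$ with $\bx'\in\cN_r(\bx)$. Their lengths are within $\Lambda_j/4$ of $m_j$. By Lemma~\ref{lem_robust}, all windows are robust in $\bx$ except with probability $Q_j^{-7}/4$. In that case they are stable in every $\bx''$, and the core of $\bx''$ arises from a substring of $\bx$ by at most $8$ edits.

Suppose that the level is low. Then $m_j\le K^{O(\log K)}$. Apply Lemma~\ref{lem_eta}(ii) and take a union bound over the substring and the edits. Some such sequence has a conflict of type (D) with probability $O(Km_j^{12}2^{-s})$. This is at most $Q_j^{-7}/4$, because $s\ge K^{1/3}$ is large. This completes the case $j=1$.

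Let $j\ge2$. Condition on the symbols in the enlarged windows $W_a(4\sigma_j)$, and assume that the windows are robust. Each child $\bx^{(a)}$ then consists of a fixed prefix, a uniformly random middle block, and a fixed suffix. The fixed parts have length at most $\Lambda_{j-1}/4$. Replace them by fresh random bits to obtain $\tilde\bx^{(a)}$. These sequences are independent and uniform, with lengths within $\ell_j\le\Lambda_{j-1}/8$ of $m_{j-1}$.

Let $r_a$ be the number of edits leading from $\bx$ to $\bx'$ that occur in the $a$-th middle block. By Lemma~\ref{lem_robust}(ii), the cuts move by at most $\lambda_j$ relative to the symbols. Hence the $a$-th child of every $\bx''\in\cN_2(\bx')$ lies in $\cN_{r_a+2}(\tilde\bx^{(a)})$.

Outside the two exceptional events above, $\bx'$ can fail to be good only if there are $a\ne b$ such that neither $\cN_{r_a+2}(\tilde\bx^{(a)})$ nor $\cN_{r_b+2}(\tilde\bx^{(b)})$ is contained in $\cG_{j-1}$. Since $r_a+r_b\le r$, induction and independence bound the probability of this by
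\[
T_j^2(r+1)Q_{j-1}^{r-10}\le7\cdot16^{10}Q_j^{r-8}\le Q_j^{r-7}/2 .
\]
\end{IEEEproof}

We now state the induction hypothesis for the sketches. Let $Y_j$ be the field of size $Q_j^{112}$. For $|\bu|\le2\Lambda_j$, let $\mu(\bu)\in Y_j$ be an injective encoding of $(|\bu|,\vt(\bu))$. Then $\mu$ separates sequences of different lengths, and also confusable sequences. For a \emph{tag} $\tau\in Y_j$, define
\[
\mu^\tau(\bx)=\big(\mu(\bx^{(0)}),\ \tau\mu(\bx^{(0)}),\ \mu(\bx^{(T_j+1)}),\ \tau\mu(\bx^{(T_j+1)})\big)\in Y_j^4 .
\]

\begin{proposition}\label{prop_ind}
For each $j\ge1$, there are a subspace $M_j\subseteq V_j$, a linear map $\iota_j$ on $V_j$ that vanishes on $M_j$, a linear map $\pi_j:M_j\to Y_j^4$, and, for each tag $\tau$, a map $h_j^\tau$ from the admissible sequences to $V_j$, with the following properties. Say that $(\bx,\bx')$ is a \emph{margin pair} if
\[
h_j^\tau(\bx)+h_j^\tau(\bx')\in M_j\quad\text{and}\quad\pi_j\big(h_j^\tau(\bx)+h_j^\tau(\bx')\big)=\mu^\tau(\bx)+\mu^\tau(\bx').
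\]
For every $\bx\in\cG_j$:
\begin{enumerate}
\item[(P1)] if $\by$ conflicts with $\bx$, then $h_j^\tau(\bx)\ne h_j^\tau(\by)$;
\item[(P2)] if $\bx'$ arises from $\bx$ by one edit and $\iota_j(h_j^\tau(\bx)+h_j^\tau(\bx'))=0$, then $(\bx,\bx')$ is a margin pair;
\item[(P3)] if $\bx'$ is an end modification of $\bx$, then $(\bx,\bx')$ is a margin pair.
\end{enumerate}
\end{proposition}
In (P1), both $\by$ and the intermediate sequence $\bz$ lie in $\cN_2(\bx)$, so they are admissible. We call $\bz\to\bx$ and $\bz\to\by$ \emph{the two edits}.

\subsection{The First Level}
Identify $Y_1^4$ with a subspace $M_1$ of $V_1$. Let $\pi_1$ be the identity and $\iota_1$ the quotient map by $M_1$. Write $T=T_1=|V_1|-8|M_1|$. Choose distinct $\beta_1,\ldots,\beta_T\in V_1$ such that
\begin{itemize}
\item no $\beta_a$ and no $\beta_a+\beta_{a+1}$ lies in $M_1$;
\item for $b\in\{1,T\}$, the coset $\beta_b+M_1$ contains no $\beta_a$ with $a\ne b$ and no $\beta_a+\beta_{a+1}$.
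\end{itemize}
To do so, first choose $\beta_1$ and $\beta_T$ in distinct nonzero cosets of $M_1$. Then choose $\beta_2,\ldots,\beta_{T-1}$ in order; at most seven cosets are forbidden at each step. Define
\[
h_1^\tau(\bx)=\sum_{a=1}^{T}\wt(\bx^{(a)})\beta_a+\mu^\tau(\bx).
\]
By Lemma~\ref{lem_pieces}, an edit changes the sum over $a$ by $0$, by some $\beta_a$, or by some $\beta_a+\beta_{a+1}$. Call this change the \emph{label} of the edit. An edit that changes a margin has label $0$, $\beta_1$ or $\beta_T$. Only the label $0$ lies in $M_1$, which gives (P2). Property (P3) is immediate.

For (P1), suppose that $h_1^\tau(\bx)=h_1^\tau(\by)$. The labels of the two edits then lie in the same coset of $M_1$. If one edit changes a margin, the choice of the $\beta_a$ forces the labels to be equal, and so $\mu^\tau(\bx)=\mu^\tau(\by)$. If neither does, then $\mu^\tau(\bx)=\mu^\tau(\by)$ directly, and again the labels are equal. In both cases, corresponding margins of $\bx$ and $\by$ have the same length and are not confusable, so they are identical.

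The cores therefore conflict. By admissibility, the conflict has type (S), so the two edits are substitutions at distance at least $K$. If one of them changes a margin, then the other changes the same margin, and their distance is less than $3\Lambda_1<K$. Otherwise each of them changes the weight parity of exactly one child, and it is the same child because the labels are equal. Their distance is then at most $m_0+2Q_*^{35}<K$. Both cases are contradictions, so (P1) holds.

\subsection{The Higher Levels}
Let $j\ge2$, and write $T=T_j$ and $Q=Q_j$. Apply Lemma~\ref{lem_pool} to $F=\F_4^{t_j}$ with $d=\lfloor t_j/200\rfloor$. Split $R=R'\oplus R''$ with $|R'|,|R''|\ge Q^{0.33}$. Using \eqref{eq_par}, identify $Y_j^4$ with a subspace of $V_{j-1}$. Put
\[
V_j=F\times V_{j-1},\qquad M_j=R''\times Y_j^4 .
\]
We call the two components of $V_j$ the \emph{outer} and \emph{inner} components. Let $\pi_j$ be the projection to $Y_j^4$, and let $\iota_j$ be the projection of the outer component to $E\oplus R'$. Fix distinct tags $\tau_1,\ldots,\tau_T\in Y_{j-1}$ for the children.

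\subsubsection{the checksum of an exceptional child}
Let $\rho=K$ if level $j$ is low, and $\rho=1$ otherwise. For a child $\bu$, consider
\[
\lfloor\vt(\bu)/\rho\rfloor\bmod(\lfloor4m_{j-1}/\rho\rfloor+2).
\]
By \eqref{eq_par}, this residue can be encoded injectively as a pair $(\chi(\bu),\chi'(\bu))\in V_{j-1}\times[6K/\rho]$. Note that $6K/\rho\le6Q^{1/4}$. By Lemmas~\ref{lem_vt} and~\ref{lem_eta}(i), the pair separates all conflicts of type (S). If the level is not low, it separates all confusable pairs.

\subsubsection{patterns and signatures}
The \emph{pattern} of an admissible sequence is the index $e$ of its child that is not good, or $\bot$ if there is none. Relative to a pattern $e$, the two margins and child $e$ (if $e\ne\bot$) are \emph{rough}. The rough pieces and their neighbours are \emph{special}. All other children are \emph{ordinary}.

Let $\mathcal O$ be the union of the offset sets of the at most four cuts that bound a rough piece. Let $q=q_e(\bx)$ be the least prime that divides no nonzero integer of the form
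\begin{equation}\label{eq_form}
o-o'+i,\qquad o,o'\in\mathcal O,\quad|i|\le4 .
\end{equation}
There are $O(\log^4Q)$ such integers, and each has $O(\log Q)$ prime divisors. Hence $q\le\log^6Q$. The prime $q$ depends only on the special pieces, and an end modification does not change it.

The \emph{signature} $\sig_e(\bx)\in R'\oplus R''$ is defined by two fixed injective encodings.
\begin{itemize}
\item Its $R'$-part encodes $q$, the flag and the length modulo $q$ of each special child, and $\chi'(\bx^{(e)})$ if $e\ne\bot$.
\item Its $R''$-part encodes the flag and the length modulo $q$ of each margin.
\end{itemize}
There are at most five special children, so both encodings fit.

\subsubsection{the sketch}
Define
\begin{equation}\label{eq_sketch}
h_{j,e}^\tau(\bx)=\Big(\sum_{a\text{ ordinary}}f(\bx^{(a)})\alpha_a+u_e+\sig_e(\bx),\ \ \sum_{a\in[T]\setminus\{e\}}h_{j-1}^{\tau_a}(\bx^{(a)})+\chi(\bx^{(e)})+\mu^\tau(\bx)\Big),
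\end{equation}
where $u_e$ and $\chi(\bx^{(e)})$ are omitted if $e=\bot$. Let $h_j^\tau(\bx)=h_{j,e}^\tau(\bx)$, where $e$ is the pattern of $\bx$.

For a fixed pattern, the \emph{$\alpha$-part} of an edit is the change that it causes in the sum over ordinary children. By Lemmas~\ref{lem_pieces}(i) and~\ref{lem_pool}(i),
\begin{equation}\label{eq_alpha}
\text{the $\alpha$-part is $0$ if no ordinary flag changes, and lies outside $\cP$ otherwise.}
\end{equation}
Also, for any sequence, the outer components computed with the patterns $e$ and $\bot$ differ by an element of $u_e+U_e+R$.

\begin{IEEEproof}[Proof of (P3) and (P2)]
An end modification preserves the children, the pattern and $q$. It therefore changes \eqref{eq_sketch} only through the $R''$-part and $\mu^\tau$. This proves (P3).

For (P2), the hypothesis says that the outer components of $\bx$ and $\bx'$ differ by an element of $R''$. If the patterns were $e$ and $\bot$, the edit would change child $e$. The outer components would then differ by an element of $u_e+U_e+R$, which is disjoint from $R$. So the patterns agree. By \eqref{eq_alpha}, the $\alpha$-part is zero and no ordinary flag changes. It follows that the $R'$-parts of the signatures agree, so no child changes its flag.

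This excludes a clean edit in a child. It also excludes a shifting edit between two children, since the sum of their flags would change. A shifting edit between a margin and a child changes the length of that special child by a nonzero integer of the form \eqref{eq_form}, by \eqref{eq_disp}. The $R'$-part would detect this. Hence no child changes, and $(\bx,\bx')$ is a margin pair.
\end{IEEEproof}

\begin{IEEEproof}[Proof of (P1)]
Suppose that $\bx$ and $\by$ conflict and have the same sketch. Since $\bx$ is good, there is an index $e_0$ such that the patterns of $\bx$, $\by$ and $\bz$ all lie in $\{e_0,\bot\}$. From here on, the argument is symmetric in $\bx$ and $\by$.

\noindent\textbf{Step 1:} the patterns of $\bx$ and $\by$ agree.

Suppose not. Let $A_1$ and $A_2$ be the $\alpha$-parts of the two edits for the pattern $\bot$. Equality of the outer components gives $A_1+A_2\in u_{e_0}+U_{e_0}+R$. One edit, say the first, changes child $e_0$, so $A_1\in U_{e_0}$. Hence $A_2\in u_{e_0}+U_{e_0}+R\subseteq\cP\setminus R$. This contradicts \eqref{eq_alpha}.

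Let $e$ be the common pattern. We evaluate $\bz$ by $h_{j,e}^\tau$, whatever its own pattern is. This is well defined: for $a\ne e$, the child $\bz^{(a)}$ lies in $\cN_1(\bx^{(a)})$ and $\bx^{(a)}$ is good, so $\bz^{(a)}$ is admissible. The two edits now cause the same change in $h_{j,e}^\tau$.

\noindent\textbf{Step 2:} neither edit changes a rough piece.

Suppose that $\bz\to\bx$ changes the rough piece $b$. Then it changes only special pieces, so its outer change lies in $R$. By \eqref{eq_alpha}, the other edit has $\alpha$-part zero as well. Hence $\sig_e(\bx)=\sig_e(\by)$.

By \eqref{eq_disp}, the difference $|\by^{(b)}|-|\bx^{(b)}|$ has the form \eqref{eq_form}. It is divisible by $q$, so it is zero. Thus $\bx^{(b)}$ and $\by^{(b)}$ have the same length and the same flag. By Lemma~\ref{lem_pieces}(i), $\bz^{(b)}$ differs from them in length or in flag. So the second edit also changes piece $b$.

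Both edits therefore affect only the special pieces $b-1$, $b$ and $b+1$, and only the cuts that bound piece $b$ can differ between $\bx$ and $\by$. By \eqref{eq_disp}, the length differences of pieces $b\pm1$ also have the form \eqref{eq_form}, so they vanish. Thus $\bx$ and $\by$ have the same cuts.

They now differ in exactly one piece. In case (D), this is Lemma~\ref{lem_pieces}(ii). In case (S), two differing pieces would have different flags, whereas the signatures agree. The two versions of that piece conflict, and they are separated as follows.
\begin{itemize}
\item If the piece is a margin, $\mu^\tau$ separates them.
\item If it is a child other than $e$, (P1) at level $j-1$ separates them.
\item If it is child $e$, the pair $(\chi,\chi')$ separates them. At a low level, we use here that the core has no conflict of type (D).
\end{itemize}
All other terms of the inner component agree. So either the inner components or the signatures differ, which is a contradiction.

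\noindent\textbf{Step 3:} neither edit is shifting.

By Step 2, both edits affect only children that are good in $\bx$ and in $\by$. Consider a shifting edit between children $a$ and $a+1$. It changes the length of the right margin of child $a$ and of the left margin of child $a+1$, and it leaves the rest of these children intact. By (P3) at level $j-1$, its inner change lies in $M_{j-1}$, and $\pi_{j-1}$ maps that change to
\begin{equation}\label{eq_tag}
(\delta',\ \tau_{a+1}\delta',\ \delta,\ \tau_a\delta)\qquad\text{with }\delta,\delta'\ne0 .
\end{equation}
Suppose that the other edit is clean, in child $b$. Its inner change also lies in $M_{j-1}$. By (P2) at level $j-1$, the image of this change has the form $(\delta',\tau_b\delta',\delta,\tau_b\delta)$. This gives $\tau_a=\tau_b=\tau_{a+1}$, which is false.

So the other edit is shifting too. By \eqref{eq_tag}, it acts at the same cut and has the same $\delta$ and $\delta'$. The two affected margins thus have the same values of $\mu$ in $\bx$ as in $\by$. They occupy the same intervals in both sequences and are not confusable, so they are identical. This gives $\bx=\by$, a contradiction.

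\noindent\textbf{Step 4:} the edits are not both clean.

Suppose that they are clean, in children $a$ and $b$. If $a=b$, then $\bx^{(a)}$ and $\by^{(a)}$ conflict, and the inner components differ by (P1) at level $j-1$.

Let $a\ne b$. Since $f(\bx)=f(\by)$, both edits change a flag by the same $\phi\ne0$. The outer change is $\phi\alpha_a\notin\cP$ if child $a$ is ordinary, and it lies in $R$ if child $a$ is special. The same holds for $b$. As the $\alpha_a$ are distinct, the two outer changes can agree only if both children are special. In that case $f(\bx^{(a)})\ne f(\by^{(a)})$, so the signatures differ, and so do the outer components. This final contradiction proves (P1), and with it Proposition~\ref{prop_ind}.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm_sketch}]
We have $\log_4|V_J|=500t_1+t_2+\cdots+t_J$. As the increments of $(t_j)$ range over $\{1,2\}$, this sum takes $\binom J2+1$ consecutive values. The least of these values increases by $t_1+J$ when $J$ increases by one. Hence every large $\nu$ equals $\log_4|V_J|$ for some choice with $J=\Theta(\sqrt\nu)$.

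Take $V=V_J$, $M=M_J$, $\iota=\iota_J$, $m=m_J$ and $\cG=\cG_J\cap\Sigma^m$. Let $h=h_J^0$, extended arbitrarily to sequences that are not admissible. Both $|M|$ and $|\iota(V)|$ are at most $Q_J^{O(1)}=2^{O(\sqrt\nu)}$. The remaining claims follow from \eqref{eq_par}, Lemma~\ref{lem_density} with $r=0$, and Proposition~\ref{prop_ind}.
\end{IEEEproof}

\section{Single-Edit Correcting Codes}\label{sec_code}
Fix $s$ as in Theorem~\ref{thm_sketch}, and large enough that $[k,1.05k]$ contains $s$ distinct primes $k_0,\ldots,k_{s-1}$. Put $D_0=2\prod_uk_u$. Call $N$ \emph{feasible} if $N=DN_0$, where
\begin{itemize}
\item $D\in\{10D_0,11D_0,\ldots,39D_0\}$, and
\item for some large $\nu$, the integer $N_0$ lies in $[4^\nu,1.1\cdot4^\nu]$ and is a multiple of $|M|\cdot|\iota(V)|$.
\end{itemize}
Here $V,M,\iota,m,\cG,h$ are given by Theorem~\ref{thm_sketch}. The real intervals $[d,1.1d]$, for integers $10\le d\le39$, cover $[10,40]$. Hence the ratio of consecutive feasible integers tends to one.

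For feasible $N$, we now construct a checksum with values in $\Z_3\times\Z_N$. A codeword consists of a \emph{head} $\bx^{\rm h}=\bx_{[m]}$ and a \emph{tail}.

\subsection{The Checksum of the Head}
Let $G_0\supseteq G_1\supseteq G_2$ be the subgroups of $\Z_N$ of orders $N_0$, $N_0/|\iota(V)|$ and $|M|$. Then $G_0=D\Z_N$ and $G_1=g\Z_N$, where $g=D|\iota(V)|=N^{o(1)}$. Also $N/2\in G_2$.

Decompose $V\cong\iota(V)\times V'\times M$ with $\ker\iota=V'\times M$. Map the three factors injectively to representatives of $G_0/G_1$, to representatives of $G_1/G_2$, and to $G_2$, respectively. The second map exists because $N_0\ge|V|$. Adding the three images gives an injection $\varphi:V\to G_0$ such that
\begin{equation}\label{eq_phi}
\varphi(v)-\varphi(v')\in G_1\ \Rightarrow\ \iota(v+v')=0,\qquad v+v'\in M\ \Rightarrow\ \varphi(v)-\varphi(v')\in G_2 .
\end{equation}

Identify $\F_k$ with $[0,k-1]$ as a set. For $\bu\in\Sigma^m$, define the integer
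\[
\theta(\bu)=\frac D2\,(\wt(\bu)\bmod2)+\sum_{u=0}^{s-1}\frac D{k_u}\,\eta^0(\bu)_u .
\]
The subgroups of $\Z_D$ of orders $2,k_0,\ldots,k_{s-1}$ form a direct sum. So $\theta(\bu)\bmod D$ determines $\eta^0(\bu)$ and the parity of $\wt(\bu)$. A substitution changes $\theta$ modulo $D$ by an element of
\[
\cB=\{D/2+iD/k_u:\ 0\le u<s,\ 1\le i<k_u\}\subseteq\Z_D .
\]
We have $\cB=-\cB$, $0\notin\cB$ and $|\cB|\le1.1K$.

\subsection{The Checksum of the Tail}
Put $r=\lfloor N^{0.1}\rfloor$ and $\beta=\lfloor N^{0.7}\rfloor$. Let $\omega$ be the largest multiple of $g$ not exceeding $N^{0.9}$, and put
\[
\Omega=N-\omega-(2r+1)\beta .
\]
The tail consists of four consecutive intervals $I_1,\ldots,I_4$. Its positions $i$ carry increasing weights $w_i$, as follows.
\begin{itemize}
\item $I_1=[m+1,m+r]$ has the weights $\omega+g,\omega+2g,\ldots,\omega+rg$.
\item $I_2$ has all integer weights $w$ with $\omega+rg<w\le\Omega$.
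\item $I_3$ has the weights $\Omega+\beta,\Omega+2\beta,\ldots,\Omega+4r\beta$. These are less than $N$.
\item $I_4$ has all integer weights $w$ with $N+2\omega<w<3N/2-2\omega$ and $(w\bmod D)\notin\cB$.
\end{itemize}
The total length $n^*$ therefore satisfies
\begin{equation}\label{eq_length}
n^*=m+\frac{3N}2-\frac{|\cB|N_0}2-o(N)\ge\frac{3N}2+0.31KN_0-o(N),
\end{equation}
where we used $m\ge0.95KN_0/1.1$. The term $0.31KN_0$ is the gain over Levenshtein's code.

Let $c(\bx)$ be the leftmost gap of minimum height in $[m,m+r]$, and let $c^*$ be the last position of $I_3$. Define
\begin{align*}
\Psi_1(\bx)&=\wt(\bx_{[c(\bx)+1,c^*]})-c(\bx)\pmod3,\\
\Psi_2(\bx)&=\theta(\bx^{\rm h})+\varphi(h(\bx^{\rm h}))+\sum_{i>m}(w_i+N/2)x_i\pmod N .
\end{align*}
Call $\bx\in\Sigma^{n^*}$ \emph{typical} if
\begin{enumerate}
\item[(T1)] $\bx^{\rm h}\in\cG$ and $c(\bx)\notin\{m,m+r\}$;
\item[(T2)] $\big|\wt(\bx_J)-|J|/2\big|\le N^{0.6}$ for every interval $J\subseteq I_2$;
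\item[(T3)] $\bx_{I_3}$ contains more than $r$ zeros and more than $r$ ones.
\end{enumerate}
A $1-o(1)$ fraction of all sequences is typical. This follows from Theorem~\ref{thm_sketch}, the bound on $a(n)$ in the proof of Lemma~\ref{lem_robust}, and Hoeffding's inequality.

\begin{proposition}\label{prop_code}
For large feasible $N$, any two confusable typical sequences have different values of $\Psi=(\Psi_1,\Psi_2)$.
\end{proposition}
\begin{IEEEproof}
Suppose that $\bx$ and $\by$ are confusable and typical, and that $\Psi(\bx)=\Psi(\by)$.

\noindent\textbf{Case 1:} $p'\le m$.

The tails agree. Reducing $\Psi_2$ modulo $D$ shows that the heads have the same $\eta^0$ and the same weight parity. So they conflict and have the same $\theta$. Since $\varphi$ is injective, they also have the same $h$. This contradicts Theorem~\ref{thm_sketch}(i).

\noindent\textbf{Case 2:} (S) holds and $p'>m$.

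A substitution at position $i$ of any sequence changes $\Psi$ by an element of the following set $L_i$:
\[
L_i=\begin{cases}
\{0\}\times\{v:(v\bmod D)\in\cB\},&i\le m,\\
\Z_3\times\{\pm w_i+N/2\},&i\in I_1,\\
\{(1,w_i+N/2),\ (-1,-w_i+N/2)\},&i\in I_2\cup I_3,\\
\{0\}\times\{\pm w_i+N/2\},&i\in I_4 .
\end{cases}
\]
Each $L_i$ is closed under negation, so it suffices to show that $L_p\cap L_{p'}=\emptyset$.

The set of a head position is disjoint from those of $I_2\cup I_3$ by the first coordinate. It is disjoint from those of $I_1\cup I_4$ by the second coordinate modulo $D$, since $D$ divides $N/2$ and the weights of $I_1$.

The weights of $I_1$ lie in $(\omega,\omega+rg]$, and $rg<\beta$. No other weight is congruent modulo $N$ to plus or minus one of them. For $I_3$, this holds because $N-w_i\equiv\omega\pmod\beta$; for the other intervals, it is clear from the ranges. The weights of $I_2\cup I_3$ are distinct modulo $N$. Those of $I_4$ are distinct modulo $N$ even up to sign. Finally, the first coordinate separates $I_2\cup I_3$ from $I_4$. So $L_p\cap L_{p'}=\emptyset$, a contradiction.

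In the remaining cases (D) holds, and we assume \eqref{eq_shift}.

\noindent\textbf{Case 3:} $p\le m<p'\le m+r$.

The tails are confusable and differ only in $I_1$. Let $\Delta=\sum_{i>m}w_i(x_i-y_i)$. This is a multiple of $g$, and $0<|\Delta|\le2\omega<N/|M|$ by Lemma~\ref{lem_vt}. Thus $\Delta\in G_1\setminus G_2$.

Reducing $\Psi_2$ modulo $D$ gives $\theta(\bx^{\rm h})=\theta(\by^{\rm h})$. Since $N/2\in G_2$, we obtain
\begin{equation}\label{eq_case3}
\varphi(h(\bx^{\rm h}))-\varphi(h(\by^{\rm h}))+\Delta\in G_2 .
\end{equation}
By \eqref{eq_phi}, $\iota(h(\bx^{\rm h})+h(\by^{\rm h}))=0$.

Let $\bz$ be $\bx^{\rm h}$ with position $p$ deleted. Then $\bz$ is also $\by^{\rm h}$ without its last symbol. Theorem~\ref{thm_sketch}(iii) gives $h(\by^{\rm h})+h(\bz)\in M$. Hence $\iota(h(\bx^{\rm h})+h(\bz))=0$, and Theorem~\ref{thm_sketch}(ii) gives $h(\bx^{\rm h})+h(\bz)\in M$. So $h(\bx^{\rm h})+h(\by^{\rm h})\in M$. Now \eqref{eq_phi} and \eqref{eq_case3} give $\Delta\in G_2$, a contradiction.

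\noindent\textbf{Case 4:} $p\le m$ and $p'>m+r$.

By \eqref{eq_shift} and (T1), both $c(\bx)$ and $c(\by)+1$ are the leftmost gap of minimum height of $\bx$ in $[m+1,m+r]$. Hence $c(\by)=c(\bx)-1$. The substring $\by_{[c(\by)+1,c^*]}$ is then $\bx_{[c(\bx)+1,c^*]}$ with one bit $b$ inserted. Here $b=y_{p'}$ if $p'\le c^*$, and $b=x_{c^*+1}$ otherwise. Therefore $\Psi_1(\by)-\Psi_1(\bx)\equiv b+1\not\equiv0\pmod 3$, a contradiction.

\noindent\textbf{Case 5:} $p>m$.

The heads agree. With $\Delta$ and $S_b$ as in Lemma~\ref{lem_vt}, we have
\begin{equation}\label{eq_case5}
\Delta+\frac N2(x_p-y_{p'})\equiv0\pmod N .
\end{equation}
Let $S_b'$ be the part of $S_b$ that comes from positions in $I_1\cup I_2$, and put $\varepsilon=2N^{0.6}$. If $p\in I_1\cup I_2$, then (T2) gives
\begin{equation}\label{eq_bal}
S_b'\le\frac{\Omega-w_p}2+\varepsilon,\qquad\text{and}\qquad S_b'\ge\frac{\Omega-w_p}2-\varepsilon\ \text{ if }p'\in I_3\cup I_4 .
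\end{equation}

Suppose first that $x_p=y_{p'}$. Lemma~\ref{lem_vt} and \eqref{eq_bal} give
\[
0<|\Delta|\le\frac{\Omega-\omega}2+\varepsilon+\Big(\frac{3N}2-2\omega-\Omega\Big)<N .
\]
This contradicts \eqref{eq_case5}.

So $x_p\ne y_{p'}$. Then $|\Delta|=w_p+S_{x_p}$ lies in $(0,3N/2)$, and \eqref{eq_case5} forces
\begin{equation}\label{eq_target}
w_p+S_{x_p}=\frac N2=\frac{\omega+\Omega}2+\Big(r+\frac12\Big)\beta .
\end{equation}
In particular, $p\in I_1\cup I_2$. We rule out two further possibilities.
\begin{itemize}
\item Suppose that $p'\in I_4$. By \eqref{eq_bal} and (T3), the left side of \eqref{eq_target} is at least $(\omega+\Omega)/2-\varepsilon+(r+1)\beta$, which is too large.
\item Suppose that $p\in I_1$ and $p'\notin I_4$. If $p'\in I_1\cup I_2$, the left side is at most $(\omega+\Omega)/2+2\varepsilon$, which is too small. If $p'\in I_3$, it is within $2\varepsilon<\beta/2$ of $(\omega+\Omega)/2+i\beta$ for an integer $i$, which is again incompatible with \eqref{eq_target}.
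\end{itemize}
Hence $p\in I_2$ and $p'\le c^*$. Then $c(\bx)=c(\by)$, and $\Psi_1(\bx)-\Psi_1(\by)\equiv x_p-y_{p'}\not\equiv0\pmod3$. This contradiction completes the proof.
\end{IEEEproof}

We can now prove the main result.

\begin{theorem}\label{thm_main}
There is an absolute constant $c>0$ such that, for all sufficiently large $n$,
\[
A(n)\ge(1+c)\,\frac{2^n}{2n}.
\]
In particular, there are binary single-edit correcting codes with redundancy at most $\log n+1-\log(1+c)$.
\end{theorem}
\begin{IEEEproof}
Put $c_0=K/(40D_0)$. Given $n$, let $N$ be the least feasible integer with $(3/2+0.3c_0)N\ge n$. Then $N=(1+o(1))\,n/(3/2+0.3c_0)$. Since $KN_0\ge c_0N$, inequality \eqref{eq_length} gives $n^*\ge n$ for large $n$.

By Proposition~\ref{prop_code}, the typical sequences with a given value of $\Psi$ form a single-edit correcting code. As $\Psi$ takes at most $3N$ values,
\[
\frac{A(n)}{2^n}\ge\frac{A(n^*)}{2^{n^*}}\ge\frac{1-o(1)}{3N}=\frac{(1-o(1))(1+0.2c_0)}{2n}.
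\]
The theorem follows with $c=0.1c_0$.
\end{IEEEproof}

\section{Conclusion}\label{sec_con}
We have shown that Levenshtein's single-edit correcting codes are not asymptotically optimal. The improvement uses the syndromes that his code leaves unused on deletions. They pay for a checksum that is nearly perfect for substitutions on a small part of the codeword.

The constant $c$ is tiny because the periodic checksum $\eta^0$ takes exponentially many values in $s$. Our result gives $\liminf nA(n)/2^n>1/2$, while the Hamming bound gives $\limsup nA(n)/2^n\le1$. Whether the sphere-packing constant $1$ can be reached remains open. It would also be useful to have an efficient encoder for codes of this size.

\end{document}
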